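\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\so}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\fG}{\mathsf{G}}
\newcommand{\fK}{\mathsf{K}}
\newcommand{\fL}{\mathsf{L}}
\newcommand{\iso}{\cong}
\newcommand{\dual}{^{\vee}}
\newcommand{\cone}[1]{\mathsf{C}\!\left(#1\right)}
\newcommand{\sRHom}{\R\mathcal{H}\mathit{om}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
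\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Autoequivalences of the universal Calabi--Yau hypersurface]
{Derived autoequivalences of the\\ universal Calabi--Yau hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fundamental group $\Z*\Z/(n+1)$ of the K\"ahler moduli space of a
Calabi--Yau hypersurface in $\P^n$ acts on its derived category, up to
shifts, as predicted by Kontsevich. We show for $n\ge3$ that this action
accounts for all autoequivalences which exist throughout the linear
system. More precisely, we compute the autoequivalence group of the
universal hypersurface: it is a central extension of
$(\Z*\Z/(n+1))\times\PGL_{n+1}$ by $\Z^2$. We also prove that an
autoequivalence of the generic hypersurface is a monodromy as soon as it
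extends over the large complex structure limit. The proof involves a
classification of spherical objects on certain singular hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The group of derived autoequivalences of a variety is easy to describe
when the canonical bundle is ample or anti-ample \cite{BO}. For a
Calabi--Yau variety it is much larger, and even for the quintic threefold
no set of generators is known. Mirror symmetry singles out a subgroup,
whose elements are monodromies in the K\"ahler moduli space. In this
paper we characterize that subgroup intrinsically for hypersurfaces in
projective space. We begin with the statements, and explain their
background afterwards.

We work over $\C$. Let $n\ge3$, let $V$ be a vector space of dimension
$w=n+1$, and let $\P\iso\P^n$ be the space of lines in $V$. By a
\emph{hypersurface} we mean any member $X$ of the linear system
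$B=|\so_\P(w)|$, however singular. The category $\Perf(X)$ of perfect
complexes has the autoequivalences
\begin{equation}\label{e:LK}
\fL(\sF)=\sF\otimes\so_X(1),\qquad
\fK(\sF)=\cone{\R\Gamma(X,\sF)\otimes\so_X\to\sF},\qquad
\fG=\fL\circ\fK.
\end{equation}
Here $\fK$ is the twist along the spherical object $\so_X$ \cite{ST}.
Canonaco and Karp \cite{CK} proved that $\fG^w\iso[2]$ when $X$ is
smooth, and the relation persists for singular $X$
(Proposition~\ref{p:orlov}). So the group
\[
\Gamma=\bigl\langle\,\fG,\fK,[1]\ \bigm|\ [1]\text{ is central},\
\fG^w=[2]\,\bigr\rangle,\qquad
\Gamma/\langle[1]\rangle=\Z*\Z/w,
\]
maps to $\Aut(\Perf(X))$ for every $X$.

The universal hypersurface $\sX\subset\P\times B$ is a smooth projective
variety. Let $\pi\colon\sX\to B$ be the projection, with fibres $X_b$.
The functors \eqref{e:LK} are the restrictions to the fibres of
autoequivalences of $\D^b(\sX)$, namely $\fL(\sF)=\sF\otimes\so(1,0)$ and
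the relative twist $\fK(\sF)=\cone{\pi^*\R\pi_*\sF\to\sF}$
\cite{Horja,Ad}. Our main result says that there is essentially nothing
else, and that there is no further relation.

\begin{thm}\label{t1}
The shift and the tensor product with $\so(0,1)$ generate a central
subgroup $\Z^2$ of $\Aut(\D^b(\sX))$, and
\[
\Aut(\D^b(\sX))/\Z^2\iso(\Z*\Z/w)\times\PGL(V).
\]
The free factors are generated by $\fK$ and $\fG$.
\end{thm}

One does not need the whole linear system: a single well chosen singular
member suffices. Call a hypersurface \emph{balanced} if in suitable
coordinates $x,y,z_1,\dots,z_{n-1}$ its equation is a polynomial in $xy$
and the $z_i$. The main example is the large complex structure limit
$xyz_1\cdots z_{n-1}=0$. Another one is
$(xy)^kz_1^{\,w-2k}+\sum z_i^w=0$ with $k=\lfloor w/2\rfloor$, which has
just two singular points.

\begin{thm}\label{t2}
Let $U\subseteq B$ be a Zariski open set containing a point $b_0$ such
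that $X_{b_0}$ is balanced, and let $\Phi$ be a $U$-linear
autoequivalence of $\Perf(\sX_U)$. Then there is a unique
$\gamma\in\Gamma$ such that $\Phi_b\iso\gamma$ on $\Perf(X_b)$ for all
$b$ in some neighbourhood of $b_0$.
\end{thm}

Both theorems come from a study of the balanced hypersurfaces themselves.
Let $\tau$ be the involution exchanging $x$ and $y$, and let
$\Lin(X)\subset\PGL(V)$ be the stabilizer of $X$.

\begin{thm}\label{t3}
Let $X$ be a balanced hypersurface.
\begin{enumerate}
\item Every spherical object $E\in\Perf(X)$ with $\tau_*E\iso E$ lies in
the $\Gamma$-orbit of $\so_X$.
\item The homomorphism $\Gamma\times\Lin(X)\to\Aut(\Perf(X))$ is
injective, and its image contains the centralizer of $\tau_*$.
\end{enumerate}
\end{thm}

For some cones the symmetry hypotheses can be dropped, and we obtain all
spherical objects and all autoequivalences (Remark~\ref{r:cone}).

To put these statements in context, recall that the K\"ahler moduli space
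$\mathcal M_K$ of a smooth hypersurface $X$ is a sphere with two
punctures and one orbifold point of order $w$. Kontsevich proposed that
transporting D-branes along loops defines a homomorphism
\[
\mu\colon\pi_1(\mathcal M_K)=\Z*\Z/w\longrightarrow
\Aut(\D^b(X))/\langle[1]\rangle,
\]
under which the two punctures give $\fL$ and $\fK$. We refer to
\cite{CK} for this circle of ideas and for the earlier work of Aspinwall
and Kuznetsov, and to \cite{HS} for a construction of such actions in a
wider setting. Once $\mu$ exists, the next question concerns its kernel
and its image. For the quintic, Brav and Thomas \cite{BT} showed that
$\Z*\Z/5$ acts faithfully already on cohomology. But $\mu$ is not
surjective, because there are twists along rational curves. Nordskova
\cite{N} has recently shown that on a very general quintic these do not
even preserve the geometric component of the space of stability
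conditions.

There is a simple reason to expect that such twists are not monodromies.
K\"ahler moduli and complex moduli vary independently, so a monodromy
should make sense for all complex structures at once, whereas rational
curves are permuted and collide as $X$ moves. Theorems~\ref{t1}
and~\ref{t2} show that this is the only obstruction: $\mu$ becomes an
isomorphism when its target is restricted to the autoequivalences that
exist universally. For the quintic it follows from \cite{BT} that
these act on the even cohomology of a general fibre through a subgroup of
infinite index in $\mathrm{Sp}_4(\Z)$.

The closest computations that we know of are those of Bayer and
Bridgeland for K3 surfaces of Picard rank one \cite{BB}, and of Burban
and Kreussler \cite{BK} and Opper \cite{Op} for singular curves of genus
one. For the local projective plane \cite{BM} and for a degenerate K3
surface \cite{Ar}, the subgroup preserving a component of the space of
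stability conditions has been determined. We do not use stability
conditions. As Ishii and Uehara do in \cite{IU}, we simplify an object by
successive twists. Our measure of complexity is its highest weight for
the $\C^*$-action on a balanced hypersurface. We control the highest
weights of $\Ext$ groups by local cohomology, a device familiar from
\cite{T,HL}, which we apply to matrix factorizations through Orlov's
equivalence \cite{O}. The key point is that $\tau$ identifies the highest
weight part of an object with its lowest weight part. The vanishing of
the first extreme weight of its $\Ext$ algebra then tells us along which
object to twist, and the vanishing of the second tells us in which
direction.

We do not determine $\Aut(\D^b(X))$ for any smooth $X$, and we do not
treat weighted projective spaces. Theorem~\ref{t2} is false for small
open sets $U$ containing no balanced member (Remark~\ref{r:lines}). We do
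not know what happens when $U$ is the locus of all smooth hypersurfaces.

\subsubsection*{\bf Notation}
We put $d=n-1=w-2$, the dimension of a hypersurface. Every hypersurface
is Gorenstein with trivial dualizing sheaf, so $[d]$ is a Serre functor
on $\Perf(X)$. An object $E\in\Perf(X)$ is spherical if
$\Ext^*(E,E)\iso\C\oplus\C[-d]$. Equivalences between categories of
perfect complexes are always of Fourier--Mukai type, i.e., they come from
dg quasi-functors. For $\sX$ this is automatic
\cite[Theorem~5.14]{Hu}. An autoequivalence of $\Perf(\sX_U)$ is
$U$-linear if it is a $\Perf(U)$-module functor; by base change it
induces autoequivalences $\Phi_b$ of the fibres \cite{BFN}. The dual of a
vector space $M$ is $M\dual$.

\tableofcontents

\section{Preliminaries on matrix factorizations}\label{s:prelim}

It will be convenient to combine the internal and the cohomological
grading. Let $\mathbb D$ be the abelian group generated by $c$ and $\chi$
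with the relation $2c=w\chi$. The \emph{charge} is the homomorphism
$\mathbb D\to\Z/w$ with $c\mapsto0$ and $\chi\mapsto1$; its kernel is
$\Z c$. The part of charge $i$ of a $\mathbb D$-graded space $H$ is
denoted by $H^{[i]}$. For the sign rule, $c$ is odd and $\chi$ is even.

Let $P$ be a polynomial ring whose variables have degree $\chi$, and let
$f\in P$ be a form of degree $w$, possibly zero. A \emph{factorization}
of $f$ is a $\mathbb D$-graded free $P$-module $E$ of finite rank with an
endomorphism $\delta$ of degree $c$ such that $\delta^2=f$. For two
factorizations, $\Hom_P(E',E)$ is a complex, whose cohomology we denote by
$\sH(E',E)$. Its elements of degree zero are the morphisms of the usual
triangulated category $\MF(f)$ of graded matrix factorizations. Shifting
the grading by $\chi$ and by $c$ gives the functors $(1)$ and $[1]$. Thus
$(w)\iso[2]$ and
\[
\Ext^*(E',E(i))\iso\sH(E',E)^{[i]}.
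\]
We write $\overline E$ for the cohomology of $E\otimes_P\C$. A
factorization is \emph{minimal} if $\delta\otimes_P\C=0$. Every object of
$\MF(f)$ has a minimal representative, unique up to isomorphism, and
$\MF(f)$ is a Krull--Schmidt category.

If $f=\sum x_if_i$, where the $x_i$ are the variables, the \emph{Koszul
factorization} is the exterior algebra over $P$ on generators $\theta_i$
of degree $\chi-c$, with $\delta=\sum(x_i\iota_i+f_i\theta_i)$. Here
$\iota_i=\partial/\partial\theta_i$. We will need the following facts
when the number of variables is $w-2$.

\begin{lemma}\label{l:koszul}
Let $g\in\C[z_1,\dots,z_d]$ be a form of degree $w$, possibly zero. Let
$R$ be its Koszul factorization, with an arbitrary shift of the grading,
and let $F\in\MF(g)$.
\begin{enumerate}
\item There are natural isomorphisms $\sH(R,F)\iso\overline F$ and
$\sH(F,R)\iso\overline F\dual$, homogeneous of degrees independent of
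$F$. They make $\sH(F,R)^{[2-i]}$ dual to $\sH(R,F)^{[i]}$.
\item The space $\sH(R,R)^{[i]}$ is zero if and only if $i=1$. For $i=0$
it is spanned by the identity, and for $i=2$ by an element $\eta$ of
degree $(w-4)c+2\chi$.
\item If $\sH(F,F)^{[1]}=0$, then $F\iso M\otimes R(j)$ for some
$j\in\Z$ and some $\Z c$-graded vector space $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the grading is not shifted.

(1) This is standard (compare \cite[\S4]{D}). The differential of
$\Hom(F,R)$ is the sum of $\sum z_i\iota_i$ and of terms which do not
lower the exterior degree. Since the Koszul complex resolves $\C$, the
map $\Hom(F,R)\to\Hom(F,\C)$ is a quasi-isomorphism. The other
isomorphism follows in the same way, because the dual of $R$ is a Koszul
factorization of $-g$ whose degrees are raised by $d(c-\chi)$. This shift
has charge $2$.

(2) By (1), $\sH(R,R)$ has dimension $\binom dk$ in degree $k(c-\chi)$,
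which has charge $-k$. Here $0\le k\le w-2$, and
$d(c-\chi)=(w-4)c+2\chi$.

(3) Multiplication by $z_i$ has charge $1$, so it is null-homotopic on
$F$. Hence $F$ is a direct summand of its tensor product $\widetilde F$
with the Koszul complex of $z_1,\dots,z_d$. For any $F'$ we have natural
isomorphisms
\[
\sH(F',\widetilde F)\iso\Hom_\C(\overline{F'},\overline F)
\iso\sH(F',\overline F\otimes R),
\]
so $\widetilde F\iso\overline F\otimes R$. By the Krull--Schmidt property
$F$ is a sum of objects $R(j)[k]$. Finally
$\sH(R(j),R(j'))^{[1]}\iso\sH(R,R)^{[1+j'-j]}$, so by (2) only one class
$j$ modulo $w$ occurs.
\end{proof}

Now let $X$ be a hypersurface with equation $f$, and let $A=P/(f)$ be its
coordinate ring. The next result is due to Orlov, and the description of
$\fG$ in it to Ballard, Favero and Katzarkov \cite{BFK}. We recall the
argument to make clear that smoothness plays no role.

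\begin{prop}\label{p:orlov}
There is an equivalence $\D^b(X)\iso\MF(f)$ under which $\so_X$ becomes
the Koszul factorization and $\fG$ becomes $(1)$. It commutes with linear
substitutions preserving $f$.
\end{prop}

\begin{proof}
By \cite[Theorem 3.10]{O}, $\MF(f)$ is the quotient of the bounded
derived category of finitely generated graded $A$-modules by the perfect
complexes. Up to a shift, the Koszul factorization corresponds to the
module $\C$. The ring $A$ is Gorenstein with parameter $0$. By
\cite[Theorem 2.5]{O}, for every $i$ the functor
$\Psi_i(\sF)=\bigoplus_{k\ge i}\R\Gamma(X,\sF(k))$ is therefore an
equivalence from $\D^b(X)$ to this quotient. Evaluation maps the triangle
$\R\Gamma(\sF)\otimes(A_{\ge1}\to A\to\C)$ to the triangle
$\Psi_1(\sF)\to\Psi_0(\sF)\to\R\Gamma(\sF)$, and it is an isomorphism on
the last terms. Since $A_{\ge1}=\Psi_1(\so_X)$ and $A$ vanishes in the
quotient, we get $\Psi_1\circ\fK\iso\Psi_0$. Together with
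$\Psi_0\circ\fL=(1)\circ\Psi_1$ this gives
$\Psi_0\circ\fG\iso(1)\circ\Psi_0$. Moreover $\Psi_0(\so_X)\iso\C[-d]$,
so a shift of $\Psi_0$ has the required properties. All these
constructions take place at the dg level.
\end{proof}

For $i\in\Z$ we put
\[
S_i=\fG^{-i}(\so_X),\qquad\fK_i=\fG^{-i}\circ\fK\circ\fG^i.
\]
Then $\fK_i$ is the twist along the spherical object $S_i$, and
$S_{i+w}\iso S_i[-2]$. The group $\Z*\Z/w$ is the semidirect product of
the free group on $\fK_0,\dots,\fK_n$ with $\Z/w$.

The objects $S_i$ come from $\P$. Consider the exceptional collection
$\sS_i=\Lambda^i(T_\P(-1))[-i]$, $0\le i\le n$. For $i<j$ we have
\begin{equation}\label{e:ext}
\Ext^*(\sS_i,\sS_j)\iso\Lambda^{j-i}V[i-j],
\end{equation}
and composition is the exterior product, up to sign. For $1\le i\le n$,
Bott's formula gives $\R\Gamma(X,\Omega_\P^{i-1}(i)|_X)=\Lambda^iV\dual$,
so $\fK(\Omega_\P^{i-1}(i)|_X)\iso\Omega^i_\P(i)|_X[1]$. Starting from
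$\fG(\so_X)\iso\so_X(1)[1-d]$, we obtain
$\fG^i(\so_X)\iso\Omega_\P^{i-1}(i)|_X[i-d]$ for $1\le i\le w$. In other
words
\[
S_i\iso\sS_i|_X\qquad\text{for }0\le i\le n.
\]
Since $X$ is anticanonical and $\Ext^*(\sS_j,\sS_i)=0$, the groups
\eqref{e:ext} do not change under restriction to $X$.

\begin{lemma}\label{l:standard}
Let $X,X'$ be hypersurfaces and let $\Phi\colon\Perf(X)\to\Perf(X')$ be
an equivalence with $\Phi(S_i)\iso S_i$ for $0\le i\le n$. Then
$\Phi\iso v_*$ for a unique $v\in\PGL(V)$ with $v(X)=X'$. It is given by
the action of $\Phi$ on $\Ext^1(S_0,S_1)=V$.
\end{lemma}

\begin{proof}
The functor $\fL^k$ is a word in the $\fK_i^{\pm1}$ composed with
$\fG^k$. So $\so(k)$ is obtained from $S_{-k}$ by twists along the $S_i$,
and hence $\Phi(\so(k))\iso\so(k)$ for all $k$. Let $\mathcal A$ be the
linear category formed by the line bundles $\so_X(k)$. It is generated by
the spaces $\Hom(\so(k),\so(k+1))=V\dual$, with quadratic relations
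$\Lambda^2V\dual$ and the relation $f$. Since $\Phi$ preserves the
quadratic relations, the automorphisms of $V\dual$ that it induces for
different $k$ are proportional. After rescaling they are all equal, and
they carry the equation of $X$ to an equation of $X'$. Thus $\Phi$ agrees
on $\mathcal A$ with some $v_*$.

The derived category of quasi-coherent sheaves on $X$ is a localization
of that of $\mathcal A$-modules. Hence $\Phi$ is determined by its
restriction to $\mathcal A$ as a quasi-functor. There are no negative
$\Ext$ groups between line bundles, so this quasi-functor is determined
by the underlying functor (see also \cite{LO}). Therefore $\Phi\iso v_*$.
The remaining assertions are clear.
\end{proof}

Finally we record the well known rigidity of objects without
self-extensions.

\begin{lemma}\label{l:rigid}
Let $Y\to T$ be a flat projective morphism to a variety, and let
$\sE,\sE'\in\Perf(Y)$. If $\sE_t\iso\sE'_t$ and $\Ext^1(\sE_t,\sE_t)=0$,
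then $\sE\iso\sE'$ over a neighbourhood of $t$. In particular, in a
family of spherical objects on a fixed hypersurface, parametrized by a
connected variety, all members are isomorphic.
\end{lemma}

\begin{proof}
Near $t$, the direct image of $\sRHom(\sE,\sE')$ is represented by a
complex of free modules whose differential vanishes at $t$. It has no
term in degree $1$, so the given isomorphism extends to a morphism over a
neighbourhood of $t$. The support of its cone is closed and does not meet
$Y_t$. For the last statement, compare the family with constant ones: the
isomorphism classes form an open partition of the base.
\end{proof}

\section{Highest weights on balanced hypersurfaces}\label{s:weights}

Throughout this section $X$ is balanced. We write its equation as
\[
f=g+xyh,\qquad g\in\C[z_1,\dots,z_d],\quad h\in\C[xy,z_1,\dots,z_d].
\]
It is invariant under $\tau$ and under the one-parameter subgroup
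$\lambda(t)\colon(x,y,z)\mapsto(tx,t^{-1}y,z)$. We give $x$, $y$ and the
$z_i$ the \emph{weights} $1$, $-1$ and $0$. We regard $\Perf(X)$ as a
subcategory of $\MF(f)$ by Proposition~\ref{p:orlov}. For
$E,E'\in\Perf(X)$ the space $\sH(E',E)$ is finite dimensional, being the
sum of the spaces $\Ext^*(E',\fG^iE)$ for $0\le i<w$.

A \emph{weighted object} is a factorization in $\Perf(X)$ with an
additional grading by weight, compatible with that of $P$, such that
$\delta$ has weight zero. We require the weights to lie all in $\Z$ or
all in $\frac12+\Z$. Then the $\Ext$ groups between weighted objects are
graded by weight. Minimal representatives exist in this setting too. If
$E$ is a weighted object, so is $\tau_*E$, with the opposite weights. We
call $E$ \emph{symmetric} if there is an isomorphism $\tau_*E\iso E$ of
weight zero. If $E$ and $E'$ are symmetric, the weights of each
$\Ext^i(E',E)$ are symmetric about zero. In particular, this space has
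weight zero if it is one-dimensional.

\begin{lemma}\label{l:weighting}
A spherical object $E$ with $\tau_*E\iso E$ has a structure of symmetric
weighted object, unique up to an isomorphism of weight zero. The algebra
$\Ext^*(E,E)$ is concentrated in weight zero.
\end{lemma}

\begin{proof}
Take $E$ minimal, choose a homogeneous basis, and let
$\xi=x\partial_x-y\partial_y$ act on the coefficients. As $\xi(f)=0$, the
commutator $[\xi,\delta]$ is a closed $P$-linear endomorphism of degree
$c$. Since $\Ext^1(E,E)=0$, it equals $[u,\delta]$ for some $P$-linear
$u$ of degree zero. The operator $\xi-u$ commutes with $\delta$ and
preserves the homogeneous components of $E$, which are finite
dimensional. Its generalized eigenspaces define a weight grading with
values in $\C$. The weights are congruent modulo $\Z$, because $E$ is
indecomposable. Adding a constant $s$ to them adds $2s$ to the weight of
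the line $\Hom(\tau_*E,E)$, so we can make the latter zero. The weights
then lie in $\frac12\Z$, and $E$ is symmetric. The other statements
follow from the remark preceding the lemma.
\end{proof}

Choosing a homogeneous basis of a weighted object, we write
\[
E=\bigoplus_kE^k\otimes\C[x,y],\qquad
\delta=\sum_{i,j\ge0}x^iy^j\delta_{ij},\qquad
\delta_{ij}\colon E^k\to E^{k-i+j},
\]
where $E^k$ is the free $\C[z_1,\dots,z_d]$-module on the basis vectors
of weight $k$. Each $(E^k,\delta_{00})$ is a factorization of $g$, namely
the weight $k$ part of $E/(x,y)E$. The maps $\delta_{10}$ and
$\delta_{01}$ are closed and have degree $c-\chi$. Up to homotopy they
commute with morphisms of weight zero, as one sees from the terms linear
in $x$ and $y$. The \emph{height} of a non-zero $E$ is the largest $k$
such that $E^k\ne0$ in a minimal representative. If $E$ is minimal and
symmetric, then $E^{-k}\iso E^k$, and these isomorphisms interchange
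$\delta_{10}$ and $\delta_{01}$ up to homotopy.

\begin{lemma}\label{l:top}
Suppose that $E^k=0$ unless $k\in\{p,p-1,\dots\}$, and that $E'^{\,k}=0$
unless $k\in\{-p',1-p',\dots\}$. Then $\Ext^*(E',E)$ has no weights above
$p+p'-1$, and its part of weight $p+p'-1$ is isomorphic to
$\sH(E'^{\,-p'},E^p)^{[1]}$. Its part of weight $p+p'-2$ is the abutment
of a natural spectral sequence whose first page is the three-term complex
\[
\sH(E'^{\,-p'},E^p)^{[2]}\longrightarrow
\begin{matrix}
\sH(E'^{\,-p'},E^{p-1})^{[1]}\\ \oplus\\ \sH(E'^{\,1-p'},E^p)^{[1]}
\end{matrix}
\longrightarrow\sH(E'^{\,-p'},E^p)^{[0]}.
\]
The two maps are the graded commutators with $\delta_{10}$ and with
$\delta_{01}$.
\end{lemma}

\begin{proof}
The complex $C=\Hom_P(E',E)$ has finite dimensional cohomology, so
$C[x^{-1}]$ is acyclic. Up to a shift, $\Ext^*(E',E)$ is therefore the
cohomology in charge zero of
\[
C[x^{-1}]/C=\bigoplus_{k\le s,\ i\ge1,\ j\ge0}C^k\,x^{-i}y^j.
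\]
Here $s=p+p'$, and $C^k$ is the weight $k$ part of $C/(x,y)C$. The
displayed summand has weight $k-i-j$. So the highest possible weight is
$s-1$, where we find the complex $C^sx^{-1}$ with the differential
induced by $\delta_{00}$. In weight $s-2$ we find
\begin{equation}\label{e:three}
C^sx^{-2}\ \oplus\ C^{s-1}x^{-1}\ \oplus\ C^sx^{-1}y.
\end{equation}
The filtration by total degree in $x$ and $y$ gives the spectral
sequence. The charges in the statement compensate those of the three
monomials.
\end{proof}

The basic example is $S=S_0$. It is the tensor product of the Koszul
factorization $R_0$ of $g$ with the exterior algebra on
$\theta_x,\theta_y$, where the latter carries the differential
$x\iota_x+y\iota_y+yh\,\theta_x$. Giving $\theta_x$ and $\theta_y$ the
weights $1$ and $-1$, we get
\[
S^1=\theta_xR_0,\qquad S^0=R_0\oplus\theta_x\theta_yR_0,\qquad
S^{-1}=\theta_yR_0.
\]
The weights are centred at zero, so this is the symmetric structure. It
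has height $1$. From now on we put $R=S^1$.

The functor $\fG$ acts on weighted objects, and so do
\begin{equation}\label{e:twists}
\fK(E)=\cone{\Ext^*(S,E)\otimes S\to E},\quad
\fK^{-1}(E)=\cone{E\to\Ext^*(E,S)\dual\otimes S}[-1].
\end{equation}
They preserve symmetry, the class of the weights modulo $\Z$, and the
weights of all $\Ext$ groups.

Let $\sT_p$ be the homotopy category, with morphisms of weight zero, of
the weighted objects $E$ such that $E^k=0$ unless
$k\in\{p,p-1,\dots\}$ and such that $E^p$ is isomorphic in $\MF(g)$ to a
sum of objects $R[i]$. The sum may be empty. By
Lemma~\ref{l:koszul}(2), $R$ is exceptional, so $\sT_p$ is closed under
cones. For $E\in\sT_p$ we put
\[
M(E)=\sH(R,E^p)^{[0]},\qquad N(E)=\sH(R,E^{p-1})^{[1]},
\]
so that $E^p\iso M(E)\otimes R$. These are cohomological functors on
$\sT_p$, related by the natural maps
\[
M(E)\xrightarrow{\ a\ }N(E)\xrightarrow{\ b\ }M(E),\qquad
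a(\phi)=\delta_{10}\,\phi\,\eta,\quad b(\psi)=\delta_{01}\,\psi.
\]
The coefficient of $xy$ in $\delta^2=f$ shows that on $E^p$
\begin{equation}\label{e:xy}
\delta_{01}\delta_{10}+\delta_{00}\delta_{11}+\delta_{11}\delta_{00}
=h|_{xy=0}\in(z_1,\dots,z_d).
\end{equation}
Hence $ba=0$, by Lemma~\ref{l:koszul}(1). For $S\in\sT_1$ we have
$M(S)=\C$, while $N(S)$ has the basis $\iota_x\eta,\ \theta_y$. Thus for
$S$ the map $a$ is injective, $b$ is surjective, and the sequence is
exact.

Now let $E\in\sT_p$, and let $E'\in\sT_{p'}$ be minimal and symmetric. We
write $M,N,a,b$ and $M',N',a',b'$ for their data. Using the symmetry of
$E'$ and the duality in Lemma~\ref{l:koszul}(1), the complex of
Lemma~\ref{l:top} becomes
\begin{equation}\label{e:complex}
M'^{\vee}\otimes M\xrightarrow{(1\otimes a,\ b'^{\vee}\otimes1)}
(M'^{\vee}\otimes N)\oplus(N'^{\vee}\otimes M)
\xrightarrow{1\otimes b\,+\,a'^{\vee}\otimes1}M'^{\vee}\otimes M.
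\end{equation}
Here we have suppressed signs, which do not affect the ranks of the maps.
Moreover $\sH(R,R)^{[1]}=0$, so the weight $p+p'-1$ does not occur in
$\Ext^*(E',E)$.

\begin{lemma}\label{l:twist}
Let $E\in\sT_p$, and let $S'\in\sT_p$ be $S$ with its weights raised by
$p-1$. Write $\Hom^*$ for morphisms of weight zero and any cohomological
degree.
\begin{enumerate}
\item The image of $b$ is the image of the natural map
$\Hom^*(S',E)\to M(E)$. The kernel of $a$ is the kernel of the natural
map $M(E)\to\Hom^*(E,S')\dual$.
\item The objects $\fK^{\pm1}(E)$ belong to $\sT_p$, and
\begin{align*}
\dim M(\fK E)&=\dim M(E)+\dim N(E)-2\rk b,\\
\dim M(\fK^{-1}E)&=\dim M(E)+\dim N(E)-2\rk a.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Take $E'=S$ in \eqref{e:complex}. Since
$0\to M'^{\vee}\to N'^{\vee}\to M'^{\vee}\to0$ is exact, the complex has
cohomology only in the middle. If $\nu\in N'^{\vee}$ is a fixed vector
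with $a'^{\vee}(\nu)=1$, then $\psi\mapsto(\psi,-\nu\otimes b(\psi))$
identifies $N$ with this cohomology. So $\Ext^*(S,E)$ has no weights
above $p-1$, and there is a natural isomorphism
$\Hom^*(S',E)\iso N(E)$, up to a fixed shift. The Serre pairing takes
values in $\Ext^d(S,S)$, which has weight zero. Hence we also have
$\Hom^*(E,S')\dual\iso N(E)$, again up to a shift.

(1) We can now view $b$ as a natural transformation $\Hom^*(S',-)\to M$
on $\sT_p$. It is non-zero on $S'$, and $M(S')=\C$. By Yoneda's lemma it
is, in each degree, a non-zero multiple of $\psi\mapsto M(\psi)(1)$. The
same argument applies to $a\dual\colon\Hom^*(-,S')\to M\dual$.

(2) The objects $\Ext^*(S,E)\otimes S$ and $\Ext^*(E,S)\dual\otimes S$
belong to $\sT_p$, and on each of them $M$ has dimension $\dim N(E)$. By
(1), applying $M$ to the two morphisms in \eqref{e:twists} gives maps of
ranks $\rk b$ and $\rk a$. The formulas follow from the long exact
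sequences.
\end{proof}

We say that an object $E$ of height $p$ has \emph{type} $i\in\Z/w$ if
$E^p$ is a sum of objects $R(-i)[k]$. Thus $S_i$ has type $i$. The
following proposition is the heart of the paper.

\begin{prop}\label{p:reduce}
Let $E\ne0$ be a symmetric object of height $p$, and suppose that the
weights $2p-1$ and $2p-2$ do not occur in $\Ext^*(E,E)$. Then for some
$i$ one of the two objects $\fK_i^{\pm1}(E)$ has height less than $p$, or
has height $p$ and a smaller value of $\dim\overline{E^p}$.
\end{prop}

\begin{proof}
Take $E$ minimal. By Lemma~\ref{l:top} and symmetry, the vanishing in
weight $2p-1$ means that $\sH(E^p,E^p)^{[1]}=0$. By
Lemma~\ref{l:koszul}(3), $E$ has a type $i$. Applying $\fG^i$, we may
assume that $E\in\sT_p$. Put
\[
m=\dim M(E)>0,\qquad e=\dim N(E),\qquad\alpha=\rk a,\qquad\beta=\rk b.
\]
We have $\alpha+\beta\le e$, because $ba=0$.

Consider \eqref{e:complex} with $E'=E$. The kernel of the first map is
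$\ker b\dual\otimes\ker a$, and the cokernel of the second is
$\operatorname{coker}a\dual\otimes\operatorname{coker}b$. Both have
dimension $(m-\alpha)(m-\beta)$. So the cohomology in the middle has
dimension
\[
2me-2\bigl(m^2-(m-\alpha)(m-\beta)\bigr)
=2m(e-\alpha-\beta)+2\alpha\beta.
\]
The spectral sequence has only three columns, so this cohomology survives
and must vanish. Therefore $\alpha=e$ or $\beta=e$.

Suppose that $e=0$. Then the differential on the second page must be a
bijection $M\dual\otimes M\to M\dual\otimes M$. In terms of
\eqref{e:three} it sends $\phi\,\eta\,x^{-2}$ to some $\phi'x^{-1}y$, and
it has degree $c$. By Lemma~\ref{l:koszul}(2) this gives
$\deg\phi'=\deg\phi+(w-3)c$. But $w\ge4$, and a non-zero finite
dimensional graded space has no automorphism of positive degree.

Hence $e>0$. By Lemma~\ref{l:twist}(2), one of the twists $\fK^{\pm1}$
replaces $m$ by $m-e$.
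\end{proof}

The next lemma deals with the end of the reduction process.

\begin{lemma}\label{l:base}
A symmetric spherical object of height $p\le1$ is a shift of some $S_i$,
and $p=1$.
\end{lemma}

\begin{proof}
Take the object $E$ minimal, and write $\bar\delta_{ij}$ for the
reduction of $\delta_{ij}$ modulo $z_1,\dots,z_d$. A power of $x$ and a
power of $y$ are null-homotopic on $E$. Specializing to the points
$(x,y,z)=(1,0,0)$ and $(0,1,0)$, at which $f$ vanishes, we see that
\begin{equation}\label{e:axes}
\overline E=\bigoplus_k\overline{E^k}\ \text{ is acyclic for }\
\sum_{i\ge1}\bar\delta_{i0}\ \text{ and for }\
\sum_{j\ge1}\bar\delta_{0j}.
\end{equation}
This excludes $p=0$. If $p=\frac12$, it says that $\bar\delta_{10}$ and
$\bar\delta_{01}$ are bijections between $\overline{E^{1/2}}$ and
$\overline{E^{-1/2}}$, which contradicts \eqref{e:xy}. So $p=1$.

The weight $1$ does not occur in $\Ext^*(E,E)$. As in the previous proof
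we may therefore assume that $E\in\sT_1$. Let $ic$ and $jc$ be the lowest
and the highest degree in $M=M(E)$. We identify $\overline{E^k}$ with
$\sH(R,E^k)$. For $k=\pm1$ the parts of charge $0$ and $2$ are then $M$
and $M\eta$. The maps $\bar\delta_{02}$ and $\bar\delta_{20}$ have degree
$c-2\chi$. So they send $M\eta$ to $M$, and regarded as endomorphisms of
$M$ they have the positive degree $(w-3)c$.

By \eqref{e:axes}, $\overline{E^1}$ is spanned by the images of
$\bar\delta_{01}$ and $\bar\delta_{02}$. The second image contains no
non-zero element of $M$ of degree $ic$, so all these elements lie in the
image of $b$. Likewise $(\bar\delta_{10},\bar\delta_{20})$ is injective
on $\overline{E^1}$, and therefore $a$ is injective in degree $jc$.

By Lemma~\ref{l:twist}(1) there are morphisms $\phi\colon E[j]\to S$ and
$\psi\colon S\to E[i]$ with $M(\phi)\ne0$ and $M(\psi)\ne0$. As
$M(S)=\C$, the composition $\psi\phi\in\Ext^{i-j}(E,E)$ is not zero.
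Since $i\le j$ and $E$ is spherical, $i=j$ and $\psi\phi$ is invertible.
Thus $E[j]$ is a direct summand of $S$, hence isomorphic to it.
\end{proof}

Heights also show that there are no unexpected relations.

\begin{prop}\label{p:faithful}
If $\gamma\in\Gamma$ sends each $S_i$ to a shift of itself, then $\gamma$
is a shift.
\end{prop}

\begin{proof}
We first claim that if $E$ has height $p$ and type $i\ne j$, then
$\fK_j^k(E)$ has height $p+1$ and type $j$ for every $k\ne0$. We may
assume that $j=0$ and that $E$ is minimal. Regard $E$ as an object of
$\sT_{p+1}$. Then $M(E)=0$, while $N(E)=\sH(R,E^p)^{[1]}$ has dimension
$e>0$ by Lemma~\ref{l:koszul}(2). Let $m_k=\dim M(\fK^kE)$. By
Lemma~\ref{l:twist}(2) we have $m_0=0$ and $m_{\pm1}=e$. Adding the two
formulas of that lemma and using $ba=0$, we also get
$m_{k+1}+m_{k-1}\ge2m_k$. Hence $m_k\ge|k|e$, which proves the claim.

Now write $\gamma=\fK_{j_r}^{k_r}\cdots\fK_{j_1}^{k_1}\fG^l$ up to a
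shift, where the word in the twists is reduced. Choose $i$ with
$i-l\not\equiv j_1$ if $r>0$. By the claim, $\gamma(S_i)$ has height
$r+1$. By Lemma~\ref{l:weighting} the height of a symmetric spherical
object depends only on its isomorphism class, so $r=0$. Comparing types,
we find that $w$ divides $l$.
\end{proof}

\section{Proof of the theorems}\label{s:proof}

A \emph{Beilinson sequence} on a hypersurface $X$ is a sequence of
spherical objects $E_0,\dots,E_n$, together with isomorphisms
$\Ext^*(E_i,E_j)\iso\Ext^*(\sS_i,\sS_j)$ for $i<j$ which are compatible
with composition. The image of $S_0,\dots,S_n$ under an autoequivalence
is an example.

Suppose that $u\in\Lin(X)$ satisfies $u_*E_i\iso E_i$ for all $i$. After
choosing such isomorphisms, $u$ acts on $\Ext^1(E_i,E_{i+1})=V$ by a
linear map $\rho_i$. Compatibility with composition gives
$\rho_{i+1}(v)\wedge\rho_i(v)=0$ for all $v\in V$. So the $\rho_i$ define
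a single element $\rho(u)\in\PGL(V)$, independent of the choices. Up to a
scalar, $u$ acts on $\Ext^*(E_i,E_j)$ as $\Lambda^{j-i}\rho(u)$. If
$E_i=\Phi(S_i)$, then Lemma~\ref{l:standard} gives
\begin{equation}\label{e:conj}
\Phi^{-1}\circ u_*\circ\Phi\iso\rho(u)_*.
\end{equation}
If $X$ is balanced and the $E_i$ are $\tau$-invariant, we give them their
symmetric structures. Then $\rho(\lambda(t))$ is defined, and it is the
one-parameter subgroup determined by the weight grading of
$\Ext^1(E_0,E_1)$.

The three theorems will be deduced from the following proposition.

\begin{prop}\label{p:main}
Let $X$ be balanced.
\begin{enumerate}
\item Every $\tau$-invariant spherical object lies in the $\Gamma$-orbit
of $\so_X$, and its symmetric structure has integral weights.
\item Let $E_0,\dots,E_n$ be a Beilinson sequence of $\tau$-invariant
objects such that $\rho\circ\lambda$ is trivial or conjugate to
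$\lambda$. Then there is $\gamma\in\Gamma$ with $\gamma(E_i)\iso S_i$ for
all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemma~\ref{l:weighting}, Proposition~\ref{p:reduce} applies as
long as the height exceeds $1$. After finitely many twists we reach an
object covered by Lemma~\ref{l:base}.

(2) By (1), the sum $E=\bigoplus E_i$ is a symmetric object with integral
weights. The weights of $\lambda$ on each $\Lambda^kV$ lie in
$\{-1,0,1\}$. By the hypothesis, symmetry and Serre duality, the same is
true of the weights of $\Ext^*(E,E)$. So Proposition~\ref{p:reduce}
applies to $E$ as long as its height is at least $2$. After applying an
element of $\Gamma$, Lemma~\ref{l:base} shows that each $E_i$ is a shift
of some $S_{\sigma(i)}$, with $\sigma(i)\in\Z/w$. We may also assume that
$E_0=S_0$.

The space $\Ext^*(S_i,S_{i+k})$ has dimension $\binom wk$ for $0<k<w$,
and dimension $2$ for $k=0$. Hence $\sigma(i+1)=\sigma(i)\pm1$ and
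$\sigma(i+2)\ne\sigma(i)$, so the sign does not depend on $i$. Suppose it
is negative. By Serre duality $\Ext^*(S_i,S_{i-k})$ lies in degree $d-k$
for $k=1,2$. This forces $E_1\iso S_{-1}[d-2]$ and
$E_2\iso S_{-2}[2d-4]$. Then $\Ext^*(E_0,E_2)$ lies in degree $2-d\ne2$,
a contradiction. So the sign is positive, and comparing degrees gives
$E_i\iso S_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
Part (1) has just been proved. The group $\Lin(X)$ commutes with
$\Gamma$, fixes each $S_i$, and acts faithfully. So injectivity follows
from Proposition~\ref{p:faithful}.

Let $\Phi$ commute with $\tau_*$, and put $E_i=\Phi(S_i)$. By
\eqref{e:conj}, $\rho(\tau)=\tau$ and $\rho\circ\lambda$ is injective.
Let $V=\bigoplus V_k$ be the weight decomposition of $\Ext^1(E_0,E_1)$.
The involution $\rho(\tau)$ exchanges $V_k$ and $V_{-k}$, so both of its
eigenspaces have dimension at least $\sum_{k>0}\dim V_k$. Since $\tau$ is
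a reflection, this sum is at most $1$. The weights are therefore
$k,0,\dots,0,-k$ for some integer $k\ge0$, and injectivity gives $k=1$.
By Proposition~\ref{p:main} and Lemma~\ref{l:standard},
$\gamma\circ\Phi\in\Lin(X)$ for some $\gamma\in\Gamma$.
\end{proof}

In a family, invariance under $\tau$ comes for free, because $\tau$ lies
in the connected group $\PGL(V)$. Let $U\subseteq B$ be open, and
consider the irreducible variety
\[
Z=\{(u,b)\in\PGL(V)\times U:\ ub\in U\}.
\]

\begin{lemma}\label{l:family}
Let $\sE_0,\dots,\sE_n\in\Perf(\sX_U)$ have spherical restrictions
$\sE_{i,b}$ to all fibres, and fix an isomorphism
$\R\pi_*\sRHom(\sE_0,\sE_1)\iso V\otimes\so_U[-1]$. Then
$u_*\sE_{i,b}\iso\sE_{i,ub}$ for all $(u,b)\in Z$. The induced maps on
$V$ define a morphism $\rho\colon Z\to\PGL(V)$ with
$\rho(u'u,b)=\rho(u',ub)\rho(u,b)$.
\end{lemma}

\begin{proof}
For fixed $b$, the objects $u^*\sE_{i,ub}$ form a family on $X_b$. It is
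parametrized by an open subset of $\PGL(V)$, which is connected and
contains the identity. So the first claim follows from
Lemma~\ref{l:rigid}. Applying that lemma again, over $Z$, we see that
locally on $Z$ the isomorphisms can be chosen algebraically. They are
unique up to scalars, which gives the other claims.
\end{proof}

Let $q\colon\sX\to\P$ be the first projection.

\begin{proof}[Proof of Theorem~\ref{t2}]
A $U$-linear equivalence preserves $\R\pi_*\sRHom$, so
Lemma~\ref{l:family} applies to $\sE_i=\Phi(q^*\sS_i)$. For $(u,b)\in Z$
the equivalence $\Phi_{ub}^{-1}\circ u_*\circ\Phi_b$ sends each $S_i$ to
$S_i$. By Lemma~\ref{l:standard} it is $\rho(u,b)_*$, and $\rho(u,b)$
maps $X_b$ to $u(X_b)$. For general $b$ the group $\Lin(X_b)$ is trivial
\cite{MM}, and then $\rho(u,b)=u$. As $Z$ is irreducible, this holds
everywhere.

In particular, the objects $\sE_{i,b_0}$ are $\tau$-invariant and satisfy
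$\rho\circ\lambda=\lambda$. By Proposition~\ref{p:main}, after composing
$\Phi$ with a word in the relative functors $\fL$, $\fK$ and $[1]$, we
may assume that $\Phi_{b_0}(S_i)\iso S_i$ for all $i$. By
Lemma~\ref{l:rigid} we may then shrink $U$ so that
$\sE_i\iso q^*\sS_i$. By Lemma~\ref{l:standard}, $\Phi_b\iso v(b)_*$,
where $v\colon U\to\PGL(V)$ is a morphism with $v(b)\in\Lin(X_b)$. It is
trivial for general $b$, hence for all $b$. Uniqueness follows from
Theorem~\ref{t3}(2).
\end{proof}

In Theorem~\ref{t1} no linearity over $B$ is assumed. It will be
replaced by compatibility with the Serre functor. By adjunction
$\omega_\sX=\so(0,-r)$, where $r=\dim B$.

\begin{lemma}\label{l:global}
Let $\Phi\in\Aut(\D^b(\sX))$ and $\sE_i=\Phi(q^*\sS_i)$.
\begin{enumerate}
\item For $i<j$ we have
$\R\pi_*\sRHom(\sE_i,\sE_j)\iso\Ext^*(\sS_i,\sS_j)\otimes\so_B$, and the
$\sE_i$ restrict to a Beilinson sequence on every fibre.
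\item If $\sE_{i,b}\iso S_i$ for all $i$ and $b$, then
$\Phi\iso u_*(-)\otimes\so(0,l)$ for some $u\in\PGL(V)$ and $l\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The anticanonical ring of $\sX$ is a Veronese subring of the
coordinate ring of $B$. The equivalence $\Phi$ commutes with
$-\otimes\omega_\sX$ and induces a graded automorphism of this ring
\cite[Proposition~6.1]{Hu}, compatibly with its action on the modules
$\bigoplus_{l\ge0}\Ext^k(\sF,\sF'\otimes\omega_\sX^{-l})$. By Serre
vanishing, the sheaf on $B$ associated with such a module is
$R^k\pi_*\sRHom(\sF,\sF')$. So $\Phi$ preserves these sheaves up to an
automorphism of $B$.

For $\sF=q^*\sS_i$ and $\sF'=q^*\sS_j$ we compute them from the
resolution $\so(-w,-1)\to\so$ of $\so_\sX$. If $i<j$ we get the trivial
bundle $\Lambda^{j-i}V\otimes\so_B$ in degree $j-i$. If $i=j$ we get
$\so_B$ in degree $0$ and $\so_B(-1)$ in degree $d$. The same therefore
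holds for $\sE_i$ and $\sE_j$. All these sheaves are locally free, so
they commute with base change. It follows that the $\sE_{i,b}$ are
spherical, and that for $i<j$ the restriction map
$\Ext^*(\sE_i,\sE_j)\to\Ext^*(\sE_{i,b},\sE_{j,b})$ is bijective. Finally
$q$ is a projective bundle, so $\Phi\circ q^*$ is fully faithful. This
proves (1).

(2) By Lemma~\ref{l:rigid}, $\sE_i$ is isomorphic to $q^*\sS_i$ locally
over $B$. The lowest cohomology sheaf of $\R\pi_*\sRHom(q^*\sS_i,\sE_i)$
is thus a line bundle $\so_B(l_i)$ in degree zero, and evaluation gives
$\sE_i\iso q^*\sS_i\otimes\so(0,l_i)$. By (1) the $l_i$ are all equal, and
we may assume that they vanish.

Every $\so_\P(k)$ is obtained from the $\sS_i$ by mutations and shifts,
so $\Phi$ fixes $\so(k,0)$ for all $k$. Since $\Phi$ commutes with
$-\otimes\omega_\sX$, it fixes all powers of the ample line bundle
$H=\so(1,r)$. For a point $s\in\sX$ we get
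$\R\Gamma(\Phi(\so_s)\otimes H^k)\iso\C$ for all $k$. By Serre vanishing
$\Phi(\so_s)$ is the structure sheaf of a point. By
\cite[Corollary~5.23]{Hu}, and because $\Phi(\so_\sX)\iso\so_\sX$, the
functor $\Phi$ is induced by an automorphism of $\sX$. This automorphism
preserves $\so(1,0)$ and $\omega_\sX$, so it descends to both $\P$ and
$B$. Hence it comes from $\PGL(V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Let $\Phi\in\Aut(\D^b(\sX))$ and $\sE_i=\Phi(q^*\sS_i)$. By
Lemma~\ref{l:global}(1) we can apply Lemma~\ref{l:family} with $U=B$.
Since $B$ is projective and $\PGL(V)$ is affine, $\rho(u,b)$ does not
depend on $b$. So $\rho$ is an endomorphism of the simple algebraic group
$\PGL(V)$. It is trivial or an automorphism, and in the second case
$\rho\circ\lambda$ is conjugate to $\lambda$.

Let $b_0$ be the point corresponding to the balanced hypersurface
$z_1^w=0$. By Proposition~\ref{p:main}, after composing $\Phi$ with a
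word in $\fL$, $\fK$ and $[1]$, we have $\sE_{i,b_0}\iso S_i$ for all
$i$. The set of $b$ such that $\sE_{i,b}\iso S_i$ for all $i$ is open by
Lemma~\ref{l:rigid}, and $\PGL(V)$-invariant by Lemma~\ref{l:family}. It
contains the orbit of $b_0$, which is the only closed orbit in $B$. Hence
it is all of $B$, and Lemma~\ref{l:global}(2) applies.

We have shown that $\Aut(\D^b(\sX))$ is generated by $\fG$, $\fK$,
$\PGL(V)$ and $\Z^2$. The subgroup $\Z^2$ commutes with all these
generators, and $\PGL(V)$ commutes with $\fG$ and $\fK$.
Lemma~\ref{l:global}(2) also applies to $\fG^w[-2]$, so $\fG^w$ is equal
modulo $\Z^2$ to some $u\in\PGL(V)$. This element is central, hence
trivial. We obtain a surjective homomorphism
\[
(\Z*\Z/w)\times\PGL(V)\longrightarrow\Aut(\D^b(\sX))/\Z^2.
\]
Let $(\gamma,u)$ be in its kernel. As $u_*$ fixes each $q^*\sS_i$, the
element $\gamma$ sends each $S_i$ on $X_{b_0}$ to a shift of itself. By
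Proposition~\ref{p:faithful}, $\gamma=1$. Then $u_*$ fixes the structure
sheaf of every point up to a shift, so $u=1$.
\end{proof}

\begin{remark}\label{r:cone}
Let $X$ be the cone with equation $g(z_1,\dots,z_d)=0$, whose vertex is a
line. The connected group $\mathrm{GL}_2$ acts on $X$ through $x$ and
$y$, and it contains $\tau$. By Lemma~\ref{l:rigid} every spherical
object is invariant under it. So $\Gamma$ acts transitively on \emph{all}
spherical objects of $\Perf(X)$.

Assume moreover that $g$ defines a smooth subscheme of $\P^{d-1}$. Then
\[
\Aut(\Perf(X))\iso\Gamma\times\Lin(X).
\]
Indeed, by Lemma~\ref{l:rigid} and \eqref{e:conj}, any autoequivalence
gives an algebraic homomorphism $\rho\colon\mathrm{SL}_2\to\Lin(X)$. The
group $\Lin(X)$ preserves the vertex and acts on $\P^{d-1}$ through a
finite group. So the representation of $\mathrm{SL}_2$ on $V$ has a
two-dimensional subrepresentation with trivial quotient. Hence
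$\rho\circ\lambda$ is trivial or conjugate to $\lambda$, and we conclude
by Proposition~\ref{p:main} and Lemma~\ref{l:standard}. For $n\ge4$ these
cones are normal projective varieties with trivial canonical sheaf.
\end{remark}

\begin{remark}\label{r:lines}
Some hypothesis on $U$ is needed in Theorem~\ref{t2}. A general quintic
threefold contains $2875$ lines $\ell$, which are disjoint and have
normal bundle $\so(-1)^2$ (see \cite[\S2.2]{N} for references). Over a
small open set $U$ they form a finite \'etale family, so the product of
the twists along the sheaves $\so_\ell(-1)$ is a $U$-linear
autoequivalence. On the even cohomology of a fibre it acts as a
non-trivial transvection in the direction of $[\so_\ell(-1)]$, and this
commutes with $\fK$. By \cite{BT} the group $\Z*\Z/5$ acts faithfully on
that space. The centralizer of $\fK$ in it consists of the powers of
$\fK$, which are transvections in the direction of $[\so_X]$. So on no
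fibre does this autoequivalence belong to the image of $\Gamma$. By
Theorem~\ref{t2}, it cannot be extended to a neighbourhood of the large
complex structure limit.
\end{remark}

\end{document}
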